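\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{result}{Result}[section]
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}

\begin{document}
\title{\textbf{Non-Hermitian random matrices with independent entries: beyond the circular law}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

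\begin{abstract}
The limiting spectrum of a symmetric matrix with independent, sparse and inhomogeneous entries can be found by counting closed walks on trees. Without symmetry the eigenvalues are unstable. When each row has only boundedly many entries of order one, their convergence has been known only for special homogeneous models.

We prove that sparse noise removes this instability for every matrix. Take any $n\times n$ matrix obeying a logarithmic moment bound, and change each entry by an amount of order one with probability $c/n$. For every $c>0$, the logarithms of the singular values of the shifted matrix are then uniformly integrable, so the eigenvalues follow the Brown measure. The noise may be discrete and may vary from entry to entry. The order $1/n$ is optimal.

We deduce a universality principle with an arbitrary deterministic shift at bounded mean degree, and a version of \'Sniady's regularization theorem that alters only $o(n)$ entries. We also obtain the limiting spectral distribution of non-homogeneous directed Erd\H os--R\'enyi graphs, of heavy tailed matrices with a profile, and of randomly perturbed digraphs.
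\end{abstract}

\noindent\textbf{Key words and phrases.} Limiting spectral distribution, non-Hermitian matrix, sparse matrix, Brown measure, small singular values, special symmetric partition.

\smallskip
\noindent\textbf{AMS 2020 Subject Classifications.} Primary 60B20; Secondary 05C80, 15A18.

\section{Introduction}\label{sec:intro}
Let $M$ be an $n\times n$ complex matrix with eigenvalues $\lambda_1,\dots,\lambda_n$ and singular values $s_1\ge\dots\ge s_n$. Put
\[
\mu_M=\frac1n\sum_{k=1}^n\delta_{\lambda_k},\qquad \nu_M=\frac1n\sum_{k=1}^n\delta_{s_k}.
\]
We call $\mu_M$ the \emph{empirical spectral distribution} (ESD). A non-random weak limit of $\mu_{M_n}$ in probability is called the \emph{limiting spectral distribution} (LSD).

In the symmetric case, one theorem of Bose, Saha, Sen and Sen covers sparse, inhomogeneous and classical Wigner matrices together. Its statement uses the set $SS(m)$ of \emph{special symmetric partitions}. These record which of the $m$ steps of a closed walk on a tree cross the same edge.

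\begin{result}[\cite{BSSS}]\label{res:sym}
Consider real symmetric matrices with independent entries $x_{ij}$, $i\le j$. Suppose that, for every $k$, $n\E x_{ij}^{2k}$ is uniformly approximated by a bounded Riemann integrable kernel $g_{2k}(i/n,j/n)$. Suppose also that the odd moments are negligible and that a Carleman condition holds. Then the LSD exists. Its $2k$th moment is a sum over $SS(2k)$ of integrals of products of the kernels.
\end{result}

We ask what remains of this when symmetry is dropped. Counting walks still gives the limit of $\nu_{M_n-z}$ for each $z\in\C$. Eigenvalues are recovered through Girko's formula (see \cite{BC})
\begin{equation}\label{girko}
\int f\,d\mu_M=\frac1{2\pi}\int_\C\Delta f(z)\Big(\int\log s\,d\nu_{M-z}(s)\Big)dz,\qquad f\in C_c^\infty(\C).
\end{equation}
The difficulty is the singularity of the logarithm at $0$. A nilpotent Jordan block and a cyclic shift differ in one entry, yet their LSDs are $\delta_0$ and the uniform law on the unit circle. We recall four results in which randomness overcomes this difficulty.

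\begin{result}[Tao and Vu \cite{TV}]\label{res:TV}
Let each of $X_n$ and $X_n'$ have i.i.d.\ entries from a fixed law with mean $0$ and variance $1$. Let $A_n$ be deterministic with $\Tr A_nA_n^*=O(n)$. Then the difference between the ESDs of $A_n+X_n/\sqrt n$ and $A_n+X_n'/\sqrt n$ tends to $0$ in probability. For $A_n=0$ the LSD is the circular law.
\end{result}

Wood \cite{Wood} extended this to noise with $n^{\varepsilon}$ non-zero entries per row. For $A_n=0$, the circular law persists whenever the mean number of non-zero entries per row diverges \cite{RT}. Variance profiles are treated in \cite{CHNR}, and recently Han and Song \cite{HS} obtained the circular law for all doubly stochastic profiles with vanishing maximal variance, under a continuity condition on the entries. In these works the entries are uniformly small. The next two results concern the other regime, in which entries of order one survive.

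\begin{result}[Bordenave, Caputo and Chafa\"\i\ \cite{BCC}]\label{res:BCC}
Let $X_n$ have i.i.d.\ entries with a bounded density and a regular tail $\Pp(|x|>u)\sim cu^{-a}$, $0<a<2$. Then the LSD of $n^{-1/a}X_n$ exists.
\end{result}

\begin{result}[Sah, Sahasrabudhe and Sawhney \cite{SSS}]\label{res:SSS}
Let $X_n$ have i.i.d.\ Bernoulli$(d/n)$ entries, with $d>0$ fixed. Then the LSD of $X_n$ exists.
\end{result}

He and Huang \cite{HH} recently proved the oriented Kesten--McKay law for random regular digraphs. The last result allows an arbitrary matrix, but uses dense Gaussian noise.

\begin{result}[\'Sniady \cite{Sniady}; see also \cite{GWZ}]\label{res:Sniady}
Let $B_n$ be bounded in norm and converge in $*$-moments to an operator $b$. Let $X_n$ have i.i.d.\ standard complex Gaussian entries. There are $\varepsilon_n\to0$ such that the LSD of $B_n+\varepsilon_nX_n/\sqrt n$ is the Brown measure of $b$.
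\end{result}

As far as we know, in the regime of Results \ref{res:BCC} and \ref{res:SSS} no limit theorem was available for entries with a general profile, or in the presence of a general shift. Theorem \ref{thm:main} below supplies both. It shows that a linear number of randomly placed entries controls the small singular values of an \emph{arbitrary} matrix. Corollary \ref{cor:kernel} is the resulting non-Hermitian counterpart of Result \ref{res:sym}. The analogues of Results \ref{res:TV} and \ref{res:Sniady} are Corollary \ref{cor:univ} and Theorem \ref{thm:small}. Hermitian matrices under this kind of noise are studied in \cite{KP}.

We share with \cite{SSS} the plan of following a determinant while randomness is added. The argument there relies on expansion properties of the random graph, which are not available next to an arbitrary matrix. We use subharmonicity in $z$ instead. It shows that small singular values can contribute to \eqref{girko} only if their singular vectors are detectable on many rows and many columns. A random new entry then tends to remove them, and this gives a differential inequality in the spirit of \cite{AB}. To control cancellations we delete a random number of rows, a form of the pinning technique of \cite{Mon,CEGHR}. We also use an interpolation of the type introduced in \cite{FL}.

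Section \ref{sec:main} contains the statements. Section \ref{sec:tools} introduces visible rows and columns and proves the subharmonicity estimate. The main results are proved in Section \ref{sec:proofs}. Section \ref{sec:disc} returns to Results \ref{res:TV}--\ref{res:Sniady} and discusses sharpness.

\section{Main results}\label{sec:main}
Write $[n]=\{1,\dots,n\}$, and let $\omega(dz)=(2\pi)^{-1}e^{-|z|}dz$, a probability measure on $\C$. For an $n\times n$ matrix $M$ and $\eta>0$ define
\[
\cS(M)=\frac1n\sum_k\big(\log^+s_k(M)\big)^2,\qquad
\cD_\eta(M)=\int\frac1n\sum_k\log\Big(1+\frac{\eta^2}{s_k(M-z)^2}\Big)\,\omega(dz).
\]
The second quantity measures the error made by replacing $s^2$ with $s^2+\eta^2$ in \eqref{girko}.

\medskip
\noindent\textbf{Assumption A.} $M_n=B_n+(w_{ij}\chi_{ij})_{i,j\le n}$, where the complex matrices $B_n$ and $W_n=(w_{ij})$ may be random. For a constant $K\ge1$:
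\begin{enumerate}
\item[(i)] The $\chi_{ij}$ are i.i.d.\ Bernoulli$(p_n)$, independent of $(B_n,W_n)$, and $1/K\le np_n\le K$.
\item[(ii)] All $|w_{ij}|\le K$. With probability tending to $1$, at most $Kn$ pairs $(i,j)$ have $|w_{ij}|<1/K$.
\item[(iii)] $\E\cS(B_n)\le K$.
\end{enumerate}

\begin{theorem}\label{thm:main}
Suppose Assumption A holds.
\begin{enumerate}
\item[(a)] There is $C=C(K)$ such that for all $0<\eta<1/2$,
\[
\limsup_{n\to\infty}\E\cD_\eta(M_n)\le C\big(\log(1/\eta)\big)^{-1/9}.
\]
\item[(b)] Suppose that for almost every $z$, $\nu_{M_n-z}$ converges weakly in probability to a non-random law $\nu_z$. Then the LSD of $M_n$ exists and equals
\begin{equation}\label{brown}
\mu=\frac1{2\pi}\Delta U,\qquad U(z)=\int\log s\,d\nu_z(s).
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
Condition (iii) holds if $\E\Tr B_nB_n^*\le Kn$. Nothing is assumed about the structure or the small singular values of $B_n$. When $\nu_z$ is the law of $|b-z|$ for an operator $b$, the measure \eqref{brown} is by definition the Brown measure of $b$.
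\end{remark}

As the noise becomes sparser, we recover the Brown measure of the unperturbed sequence.

\begin{theorem}\label{thm:small}
Let $B_n$ and $W_n$ be deterministic, with $\cS(B_n)\le K$ and $1/K\le|w_{ij}|\le K$. Suppose $\nu_{B_n-z}\to\nu_z$ weakly for almost every $z$, and define $\mu$ by \eqref{brown}. Let $M_n^c=B_n+(w_{ij}\chi_{ij})$ with $p_n=c/n$. Then for every bounded continuous $f$,
\[
\lim_{c\downarrow0}\limsup_{n\to\infty}\E\Big|\int f\,d\mu_{M_n^c}-\int f\,d\mu\Big|=0.
\]
In particular, there are $c_n\to0$ such that $M_n^{c_n}$ has LSD $\mu$.
\end{theorem}

We now specialize to independent entries, whose laws may depend on $i$, $j$ and $n$.

\medskip
\noindent\textbf{Assumption B.} $X_n=(x_{ij})$ has independent complex entries. For constants $K\ge1$ and $0<\alpha\le2$:
\begin{enumerate}
\item[(i)] $n\E\min(|x_{ij}|^2,|x_{ij}|^\alpha)\le K$ and $n\big|\E x_{ij}\one_{\{|x_{ij}|\le1\}}\big|\le K$ for all $i,j$.
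\item[(ii)] $n\Pp(1/K\le|x_{ij}|\le K)\ge1/K$ for all $i\ne j$.
\end{enumerate}

\begin{cor}\label{cor:univ}
Let $X_n$ and $X_n'$ satisfy Assumption B, and let $|x_{ij}|$ and $|x_{ij}'|$ have the same law for all $i,j$. Let $A_n$ be deterministic with $\sup_n\cS(A_n)<\infty$. Then for every bounded continuous $f$,
\[
\int f\,d\mu_{A_n+X_n}-\E\int f\,d\mu_{A_n+X_n'}\to0\quad\text{in probability}.
\]
\end{cor}

\begin{cor}\label{cor:kernel}
Let $X_n$ satisfy Assumption B. Suppose that for every $k\ge1$, and every $T$ in an unbounded subset of $[1,\infty)$, there is a bounded Riemann integrable $g^T_{2k}$ on $[0,1]^2$ with
\[
\max_{i\ne j}\Big|n\E|x_{ij}|^{2k}\one_{\{|x_{ij}|\le T\}}-g^T_{2k}(i/n,j/n)\Big|\to0 .
\]
Then the LSD of $X_n$ exists, is rotation invariant, and depends only on the kernels $g^T_{2k}$.
\end{cor}

The limit is determined by sums over special symmetric partitions; see \eqref{starmoments}. For bounded entries, condition (ii) of Assumption B amounts to $\inf g_4>0$.

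\section{Regularized determinants and visible coordinates}\label{sec:tools}
From now on $z$ is a random point with law $\omega$, independent of everything else, and $\E$ includes the average over $z$. The letter $C$ denotes constants that depend only on $K$.

We call $\gamma\ge1$ the \emph{level}, and always put $\eta=e^{-\gamma/2}$. For a matrix $N$ with $n$ columns and with rows indexed by $I\subset[n]$, define
\[
\Phi_\gamma(N)=\log\det(NN^*+\eta^2),\quad L=\eta^2(NN^*+\eta^2)^{-1},\quad R=\eta^2(N^*N+\eta^2)^{-1}.
\]
Set $\Phi_\infty(N)=\log\det NN^*$, and note that $\partial_\gamma\Phi_\gamma=-\Tr L$. The matrices $L$ and $R$ are soft projections onto the left and right singular vectors with $s\lesssim\eta$. Put
\[
l_i(N)=-\log L_{ii}\ge0,\qquad r_j(N)=-\log R_{jj}\ge0 .
\]
Deleting rows increases $R$, and so decreases each $r_j$.

\begin{definition}
Row $i\in I$ is \emph{visible} if $l_i\le\gamma/10$. Column $j$ is \emph{visible} if $r_j\le\gamma/10$. We write $n\theta^L$ and $n\theta^R$ for the numbers of visible rows and columns, and set $\theta=\min(\theta^L,\theta^R)$.
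\end{definition}

The inequality $s_{2k-1}(M+M')\le s_k(M)+s_k(M')$ gives
\[
\cS(M+M')\le C(1+\cS(M)+\cS(M')).
\]
By Cauchy--Schwarz, any $m$ of the numbers $\log^+s_k(M)$ sum to at most $\sqrt{mn\cS(M)}$. Hence, if $N'$ is obtained from a square matrix $N$ by deleting $m$ rows, interlacing gives
\begin{equation}\label{delete}
-\gamma m\le\Phi_\gamma(N)-\Phi_\gamma(N')\le m+2\sqrt{mn\cS(N)} .
\end{equation}

\begin{lemma}\label{lem:apriori}
Suppose $\E\cS(M)\le K$. Then $Z=n^{-1}\sum_k|\log s_k(M-z)|$ satisfies $\E Z^2\le C$. Also $|\Phi_\gamma(M-z)|\le n(1+2Z)$ for $1\le\gamma\le\infty$.
\end{lemma}
\begin{proof}
Since $\prod_ks_k(M-z)=\prod_k|\lambda_k-z|$, we have
\[
\sum_k\log^-s_k(M-z)\le\sum_k\log^+s_k(M-z)+\sum_k\log^-|\lambda_k-z| .
\]
Now use $\sup_\lambda\int(\log^-|\lambda-z|)^2\omega(dz)<\infty$. The last claim follows from $|\log(s^2+\eta^2)|\le1+2|\log s|$.
\end{proof}

The next lemma describes the effect of changing one row.

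\begin{lemma}\label{lem:row}
Fix a row $i\in I$ and weights with $1/K\le|w_j|\le K$. Let $N^{(i)}$ be $N$ without row $i$. There are vectors $\bx,\by_1,\dots,\by_n\in\C^{n+1}$ with
\[
\|\bx\|^2=e^{l_i(N)-\gamma},\qquad \|\by_j\|^2=|w_j|^2e^{-r_j(N^{(i)})},
\]
such that, for real $\xi_j$, adding $(\xi_jw_j)_{j\le n}$ to row $i$ changes $\Phi_\gamma$ by
\begin{equation}\label{rowchange}
\log\Big\|\bx+\sum_j\xi_j\by_j\Big\|^2-\log\|\bx\|^2 .
\end{equation}
The first norm in \eqref{rowchange} is at least $\eta$.

Let $\Delta_{ij}$ be the change of $\Phi_\gamma$ when $w_j$ is added to the single entry $(i,j)$, and let $\tilde r_j=\min(r_j,\gamma)$. Then $|\Delta_{ij}|\le\gamma+C$ and
\begin{equation}\label{gain}
\Delta_{ij}\ge0.8\,\gamma\,\one_{\{\text{row $i$ and column $j$ are visible}\}}-\big(\tilde r_j(N)-\tilde r_j(N^{(i)})\big)-C .
\end{equation}
\end{lemma}
\begin{proof}
Let $v^*$ be row $i$ and let $R'=R(N^{(i)})$. Put $\bx=(R'^{1/2}v,\eta)$ and $\by_j=(\bar w_jR'^{1/2}e_j,0)$. By the Schur complement formula,
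\[
e^{\Phi_\gamma(N)-\Phi_\gamma(N^{(i)})}=\eta^2+v^*R'v=\|\bx\|^2=\eta^2/L_{ii}.
\]
This proves the statements up to \eqref{rowchange}. The bound on $|\Delta_{ij}|$ follows from $\|\by_j\|\le K$ and $\|\bx\|,\|\bx+\by_j\|\ge\eta$.

The Sherman--Morrison formula gives $R(N)=R'-R'vv^*R'/\|\bx\|^2$. Thus $|w_j|^2R(N)_{jj}$ is the squared distance from $\by_j$ to the line $\C\bx$. Consequently
\begin{equation}\label{lower}
\|\bx+\by_j\|^2\ge K^{-2}e^{-\tilde r_j(N)} .
\end{equation}
If $i$ and $j$ are visible, this gives $\Delta_{ij}\ge0.8\gamma-C$. In general, either $\|\by_j\|\le\|\bx\|/2$, and then $\Delta_{ij}\ge-\log4$, or else $\|\bx\|^2\le4K^2e^{-\tilde r_j(N^{(i)})}$. In the second case \eqref{lower} gives $\Delta_{ij}\ge-(\tilde r_j(N)-\tilde r_j(N^{(i)}))-C$.
\end{proof}

The following estimate is the basis of all our arguments. It says that $n/\gamma$ singular values at level $\gamma$ force a positive fraction of the rows and of the columns to be visible. It uses no randomness other than that of $z$.

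\begin{prop}\label{prop:spread}
Let $M$ be a random $n\times n$ matrix with $\E\cS(M)\le K$. Let $I\subset[n]$ be a random set, and let $N$ consist of the rows $I$ of $M-z$. Then for all $\gamma\ge1$,
\[
\frac\gamma n\,\E\Tr L(N)\le C\Big(\big(\E\theta(N)\big)^{1/3}+\frac1\gamma\Big).
\]
\end{prop}
\begin{proof}
As $\Tr L\le n$, we may assume that $\gamma$ exceeds a large absolute constant. Fix $M$, $I$ and a disc $\Omega$ with centre $\zeta$ and radius $\rho\le1$. Write $\langle\cdot\rangle$ for the average over $z\in\Omega$. Put
\[
\varepsilon=\gamma/80,\qquad \cS_\zeta=1+\cS(M)+\log^2(1+|\zeta|),\qquad J=\{i\in I:\langle l_i\rangle\le\varepsilon\}.
\]
The set $J$ does not depend on $z\in\Omega$.

\smallskip
\noindent\textbf{Step 1: $L$ is small outside $J$.} For $H\subset I$, let $f_H(z)$ be $\Phi_\gamma$ of the rows $I\setminus H$ of $M-z$. By the Cauchy--Binet formula, $e^{f_H}$ is a sum of squared moduli of polynomials of degree at most $n$. So $f_H$ is subharmonic, and $f=f_\emptyset$ has Riesz mass at most $2n$.

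Let $\kappa(z)\ge0$ be the mean of $f$ over the disc $D(z,2\rho)$, minus $f(z)$. For the function $\log|z-u|$ this difference has integral $\pi\rho^2$ over $\C$. Hence
\begin{equation}\label{kappa}
\int_\C\kappa(z)\,dz\le2\pi\rho^2n .
\end{equation}
Let $L_H$ be the principal submatrix of $L$ on $H$. Jacobi's identity and Hadamard's inequality give
\[
f_H-f-\gamma|H|=\log\det L_H\le-\sum_{i\in H}l_i .
\]
Take $z\in\Omega$ and $H\subset I\setminus J$. Since $D(z,2\rho)\supset\Omega$ and $l_i\ge0$, each $l_i$ with $i\in H$ has mean at least $\varepsilon/4$ over $D(z,2\rho)$. The sub-mean inequality for $f_H$ therefore yields
\[
\log\det L_H(z)\le\kappa(z)-\varepsilon|H|/4 .
\]
Let $P$ be the projection onto the coordinates $I\setminus J$, and let $q=\lceil8\kappa(z)/\varepsilon+n/\gamma^2\rceil$. The product of the $q$ largest eigenvalues of $PLP$ is at most the sum of its principal minors of order $q$. So the $q$th eigenvalue is at most
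\[
(en/q)\,e^{\kappa/q-\varepsilon/4}\le e\gamma^2e^{-\varepsilon/8}\le e^{-\varepsilon/10}.
\]
(If $q>|I\setminus J|$, that eigenvalue is taken to be $0$.)

\smallskip
\noindent\textbf{Step 2: the small singular values belong to the submatrix on $J$.} Let $V$ be spanned by the eigenvectors of $L$ with eigenvalue at least $e^{-\varepsilon/20}$. Then $\dim V\ge\Tr L-ne^{-\varepsilon/20}$, and $\|N^*v\|^2\le e^{\varepsilon/20-\gamma}\|v\|^2$ on $V$.

The projection $P_V$ onto $V$ satisfies $P_V\le e^{\varepsilon/20}L$. Also $PP_VP$ and $P_VPP_V$ have the same non-zero eigenvalues. By Step 1, $\|Pv\|\le e^{-\varepsilon/40}\|v\|$ on a subspace of $V$ of codimension less than $q$.

At most $Cn\cS_\zeta/\gamma^2$ singular values of $N$ exceed $e^{\varepsilon/80}$. We further require $Pv$ to be orthogonal to the corresponding left singular vectors. Then $\|N^*Pv\|\le e^{-\varepsilon/80}\|v\|$. Let $M_J$ be the principal submatrix of $M$ on $J$. The vector $u=v-Pv$ is supported on $J$, and
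\[
\|(M_J-z)^*u\|\le\|N^*u\|\le2e^{-\varepsilon/80}\|v\|\le e^{-\varepsilon/100}\|u\| .
\]
Thus $M_J-z$ has at least $\Tr L-C\kappa(z)/\gamma-Cn\cS_\zeta/\gamma^2$ singular values not exceeding $e^{-\varepsilon/100}$.

On the other hand, $\det(M_J-z)$ is a product of $|J|$ factors $\lambda-z$, and $\langle-\log|\lambda-z|\rangle\le\log(e/\rho)$. Hence
\[
\Big\langle\sum_k\log^-s_k(M_J-z)\Big\rangle\le C\sqrt{|J|n\cS_\zeta}+|J|\log(e/\rho).
\]
Together these bounds give
\begin{equation}\label{disc}
\frac\gamma n\langle\Tr L\rangle\le C\Big(\frac{\langle\kappa\rangle}n+\frac{\cS_\zeta}\gamma+\log(e/\rho)\sqrt{\cS_\zeta|J|/n}\Big).
\end{equation}

\smallskip
\noindent\textbf{Step 3: conclusion.} Apply \eqref{disc} to the transpose of $M$, with all rows kept. We have $\Tr L(N)\le\Tr R(M-z)$ by interlacing, and $r_j(N)\le r_j(M-z)$. So \eqref{disc} also holds with $J$ replaced by $J'=\{j:\langle r_j(N)\rangle\le\varepsilon\}$, and with $\kappa$ replaced by another function satisfying \eqref{kappa}.

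By Markov's inequality, each element of $J$ or $J'$ is invisible on at most $1/8$ of $\Omega$. So on at least half of $\Omega$, at least half of $J$ and at least half of $J'$ are visible. It follows that $\min(|J|,|J'|)/n\le4\langle\theta\rangle$.

Now let $\zeta$ have law $\omega$. A uniform point of $\Omega$ then has a density within a factor $e$ of that of $\omega$. Taking expectations and using Cauchy--Schwarz,
\[
\frac\gamma n\E\Tr L\le C\big(\rho^2+\gamma^{-1}+\log(e/\rho)\sqrt{\E\theta}\big).
\]
Choose $\rho=(\E\theta)^{1/4}$, or let $\rho\to0$ if $\E\theta=0$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:small} and the corollaries}\label{sec:proofs}
We first work with Poisson noise. Let $(B,W)$ be random, with $\E\cS(B)\le K$ and $1/K\le|w_{ij}|\le K$ for all $i,j$. Let $\xi_{ij}(t)$ be independent Poisson processes of rate $1/n$, independent of $(B,W)$. We call their points \emph{edges}. For $0\le t\le2K$ put
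\[
M(t)=B+(w_{ij}\xi_{ij}(t)),\qquad \varphi(t,\gamma)=\frac1n\E\Phi_\gamma(M(t)-z).
\]
Then $\E\cS(M(t))\le C$, and $\varphi$ decreases in $\gamma$.

We use three standard facts about a Poisson process with finite intensity $t\pi$; see \cite{LP}. Let $D_xF$ be the change in a functional $F$ when a point $x$ is added, and suppose these changes are bounded. Then
\[
\frac d{dt}\E F=\int\E D_xF\,\pi(dx),\qquad \operatorname{Var}F\le t\int\E(D_xF)^2\,\pi(dx).
\]
The third fact is Mecke's formula: the expected sum of a functional over the points of the process is obtained by adding an independent point and integrating against $t\pi$. By Lemma \ref{lem:row},
\begin{equation}\label{lip}
\frac1n\E\big|\Phi_\gamma(M(t)-z)-\Phi_\gamma(M(t')-z)\big|\le(\gamma+C)|t-t'| .
\end{equation}

We treat three ranges of levels in turn: those of order $n$, the intermediate ones, and the bounded ones. The first lemma amounts to the bound $s_n(M(t)-z)\ge e^{-o(n)}$.

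\begin{lemma}\label{lem:top}
Suppose $t=t_n$ is bounded away from $0$. Then $\varphi(t,\delta n)-\varphi(t,\infty)\to0$ for every $\delta>0$.
\end{lemma}
\begin{proof}
Kleitman's theorem \cite{Kl} states that if $d$ vectors in a normed space have norm at least $u$, then at most $\binom d{\lfloor d/2\rfloor}\le2^d/\sqrt{d+1}$ of their subset sums lie in an open ball of radius $u/2$.

Let $\xi_1,\dots,\xi_n$ be independent Poisson$(\lambda/n)$ variables, and suppose $\sigma n$ of the vectors $\by_j$ have norm at least $u$. Generate the $\xi_j$ by thinning Poisson$(2\lambda/n)$ variables with fair coins. Kleitman's theorem and Jensen's inequality give
\begin{equation}\label{LO}
\Pp\Big(\Big\|\bx+\sum_j\xi_j\by_j\Big\|<u/2\Big)\le(2\lambda\sigma)^{-1/2}.
\end{equation}

Put $\gamma=\delta n/2$ and $N=M(t)-z$. Fix an integer $Q\ge4$. Choose $\lambda$ uniformly from $\{Q^2,Q^4,\dots,Q^{2Q}\}$ and $i$ uniformly from $[n]$. Add $(\xi_jw_{ij})_j$ to row $i$, and let $\Delta$ be the change in $\Phi_\gamma$.

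Given $\lambda$, the new edge configuration has density $n^{-1}\sum_ie^{-\lambda}(1+\lambda/t)^{d_i}$ with respect to the old one, where $d_i$ is the number of edges in row $i$. This density is an average of $n$ i.i.d.\ variables with mean one and bounded variance. By Lemma \ref{lem:apriori} and Cauchy--Schwarz, $\E\Delta=O(\sqrt n)$.

We next bound the negative part of $\Delta$, using \eqref{rowchange}. Let $\sigma$ be the fraction of $j$ with $\|\by_j\|\ge e^{-\sqrt n}\|\bx\|$. At most one value of $\lambda$ satisfies $1/Q<\lambda\sigma<Q$. If $\lambda\sigma\le1/Q$, then with probability $1-1/Q-o(1)$ none of these $\by_j$ is chosen and $\Delta\ge-\log4$. If $\lambda\sigma\ge Q$, we apply \eqref{LO}. Altogether,
\[
\Pp(\Delta<-3\sqrt n)\le2Q^{-1/2}+o(1).
\]
We always have $\Delta\ge-\gamma-\log(1+s_1(N)^2)$, and the last term has mean $O(\sqrt n)$. Thus $\E\Delta^-\le2Q^{-1/2}\gamma+o(n)$.

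Finally suppose row $i$ is visible and $\theta^R\ge1/Q$. Then $\|\bx\|^2\le e^{-0.9\gamma}$, while $\|\by_j\|^2\ge K^{-2}e^{-\gamma/10}$ for each visible $j$. For large $n$, \eqref{LO} shows that $\Delta\ge\gamma/2$ with conditional probability at least $1/2$. Hence $\E\Delta^+\ge(\gamma/4)(\E\theta-1/Q)$.

Comparing the three estimates and letting $Q\to\infty$, we obtain $\E\theta\to0$. Proposition \ref{prop:spread} now gives $\E\Tr L\to0$, so that $\Pp(s_n(N)^2\le e^{-\delta n/2})\to0$. Outside this event, $(\Phi_{\delta n}-\Phi_\infty)/n\le e^{-\delta n/2}$. Lemma \ref{lem:apriori} shows that the event itself contributes $o(1)$.
\end{proof}

The second lemma shows that a small amount of extra noise pays for doubling the level.

\begin{lemma}\label{lem:double}
For $\gamma\ge1$, $1\le m\le n$ and $0\le t<t+\tau\le2K$,
\[
\varphi(t+\tau,2\gamma)\ge\varphi(t,\gamma)-C\Big((\tau\gamma)^{-1/5}+\frac{\tau\gamma}m+\tau+\frac1\gamma+\frac{m\gamma}n+\sqrt{\frac mn}\Big).
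\]
\end{lemma}
\begin{proof}
Choose $k$ uniformly from $\{0,\dots,m-1\}$, and let $I$ be a uniform subset of $[n]$ of size $n-k$. For $0\le u\le1$, let $N(u)$ consist of the rows $I$ of $M(t+u\tau)-z$. Put $\psi(u)=n^{-1}\E\Phi_{(1+u)\gamma}(N(u))$. Then, with all quantities taken at level $(1+u)\gamma$,
\[
\psi'(u)=\frac\tau{n^2}\E\sum_{i\in I}\sum_j\Delta_{ij}-\frac\gamma n\E\Tr L .
\]
We insert \eqref{gain}. Let $\varrho_k\in[0,2\gamma]$ be the expectation of $n^{-1}\sum_j\tilde r_j$ when $k$ uniformly chosen rows are deleted. The terms $\tilde r_j(N)-\tilde r_j(N^{(i)})$ are non-negative. Given $k$, their expected average over $i\in I$ and $j\in[n]$ is $\varrho_k-\varrho_{k+1}$. The average over $k$ telescopes, and is at most $2\gamma/m$.

With $x=\E\theta(N(u))$, Proposition \ref{prop:spread} therefore gives
\[
\psi'(u)\ge0.8\,\tau\gamma x^2-Cx^{1/3}-C\Big(\frac{\tau\gamma}m+\tau+\frac1\gamma\Big).
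\]
For every $x\ge0$, the first two terms sum to at least $-C(\tau\gamma)^{-1/5}$. Integrate over $u$, and use \eqref{delete} at $u=0$ and $u=1$.
\end{proof}

Iterating Lemma \ref{lem:double} takes us from a bounded level to the determinant itself.

\begin{lemma}\label{lem:iterate}
Fix $\gamma\ge1$. Let $t$ and $t'$, which may depend on $n$, satisfy $0\le t'\le t-3\gamma^{-2/3}$ and $t\le2K$. Then
\[
\varphi(t,\infty)\ge\varphi(t',\gamma)-C\big(\gamma^{-1/15}+t-t'\big)-o(1).
\]
\end{lemma}
\begin{proof}
Fix $0<\delta<1$. For each level $\gamma_a=2^a\gamma<\delta n$, $a\ge0$, put
\[
\Gamma_a=\min(\gamma_a,n/\gamma_a)^{1/3},\qquad \tau_a=\Gamma_a/\gamma_a,\qquad m_a=\lceil n/(\gamma_a\Gamma_a)\rceil .
\]
Since $m_a\ge\Gamma_a^2$, the error in Lemma \ref{lem:double} is at most $C\Gamma_a^{-1/5}$. Moreover,
\[
\sum_a\Gamma_a^{-1/5}\le C(\gamma^{-1/15}+\delta^{1/15}),\qquad\sum_a\tau_a\le3\gamma^{-2/3}.
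\]
Increase $\tau_0$ so that $\sum_a\tau_a=t-t'$. As $m_0\to\infty$, this adds at most $C(t-t')+o(1)$ to the error. Applying Lemma \ref{lem:double} at the successive levels, we find
\[
\varphi(t,\delta n)\ge\varphi(t',\gamma)-C(\gamma^{-1/15}+\delta^{1/15}+t-t')-o(1).
\]
Use Lemma \ref{lem:top} and let $\delta\to0$.
\end{proof}

It remains to control bounded levels at a \emph{given} time $t$. For this we replace the edges by independent diagonal terms. In the next two lemmas $\gamma$ is fixed, and $C_\gamma$ depends only on $\gamma$ and $K$. We condition on $(B,W,z)$ and write $\E'$ for the conditional expectation.

For an $n\times n$ matrix $N$ and diagonal matrices $\mathsf U,\mathsf V\ge\eta$, put
\[
\mathcal H=\begin{pmatrix}\mathsf U&N\\-N^*&\mathsf V\end{pmatrix},\qquad G=\mathcal H^{-1}.
\]
We write $\bar j=n+j$, $a_i=G_{ii}$ and $b_j=G_{\bar j\bar j}$. The Hermitian part of $\mathcal H$ is at least $\eta$, so $\|G\|\le1/\eta$. Conjugation by $\diag(1,-1)$ turns $\mathcal H$ into $\mathcal H^*$, so $|G_{kl}|=|G_{lk}|$. Further,
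\begin{equation}\label{expand}
a_i=(\mathsf U+N\mathsf V^{-1}N^*)^{-1}_{ii},\qquad
\det\mathcal H=\sum_{|I|=|J|}\ \prod_{i\in I}\mathsf U_i\prod_{j\in J}\mathsf V_j\,|\det N_{I^c,J^c}|^2 .
\end{equation}
For $\mathsf U=\mathsf V=\eta$ we have $\log\det\mathcal H=\Phi_\gamma(N)$, $a_i=L_{ii}/\eta$ and $b_j=R_{jj}/\eta$.

Let $\hat a_i$ and $\hat b_j$ denote independent variables with the conditional laws of $a_i$ and $b_j$ for $N=M(t)-z$ and $\mathsf U=\mathsf V=\eta$. For $0\le s\le t$ we define \emph{system $s$} as follows. Start from $N=M(s)-z$ and $\mathsf U=\mathsf V=\eta$. For each pair $(i,j)$, independently:
\begin{itemize}
\item add to $\mathsf U_i$ a Poisson$((t-s)/n)$ number of independent copies of $|w_{ij}|^2\hat b_j$;
\item add to $\mathsf V_j$ a Poisson$((t-s)/n)$ number of independent copies of $|w_{ij}|^2\hat a_i$.
\end{itemize}
The added terms are called \emph{row potentials} and \emph{column potentials}. System $t$ is the original model, and system $0$ has no edges. Let $v^s_k(\beta)=\E'[G_{kk}/(1+\beta G_{kk})]$ in system $s$.

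\begin{lemma}\label{lem:cavity}
Uniformly in $0\le s\le t$,
\[
\epsilon(s):=\frac1n\sum_{k\le2n}\ \sup_{0\le\beta\le2K^2/\eta}\big|v_k^s(\beta)-v_k^t(\beta)\big|\le C_\gamma n^{-1/2}.
\]
\end{lemma}
\begin{proof}
Fix signs $\sigma_k$ and numbers $\beta_k\in[0,2K^2/\eta]$. Let $G^k$ be the inverse of $\mathcal H$ with $\beta_k$ added to its $k$th diagonal entry. Denote its diagonal entries by $a_i^k$ and $b_j^k$. Then
\[
G^k_{xy}=G_{xy}-\frac{\beta_kG_{xk}G_{ky}}{1+\beta_kG_{kk}},\qquad G^k_{ky}=\frac{G_{ky}}{1+\beta_kG_{kk}} .
\]
So $F=\sum_k\sigma_kG^k_{kk}$ has mean $\sum_k\sigma_kv_k^s(\beta_k)$. We differentiate this mean in $s$.

A potential $\beta$ at row $i$ changes $G^k_{kk}$ by $-G^k_{ki}G^k_{ik}\,\beta/(1+\beta a_i^k)$. A column potential acts in the same way.

An edge $(i,j)$ of weight $w=w_{ij}$ adds $\mathsf A=\left(\begin{smallmatrix}0&w\\-\bar w&0\end{smallmatrix}\right)$ to $\mathcal H$ on the coordinates $e=\{i,\bar j\}$. It changes $G^k_{kk}$ by
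\[
-\sum_{x,y\in e}G^k_{kx}\mathsf T_{xy}G^k_{yk},\qquad \mathsf T=(\mathsf A^{-1}+G^k_{ee})^{-1}.
\]
We have $\mathsf T=\mathsf A-\mathsf A\tilde G_{ee}\mathsf A$, where $\tilde G$ is the inverse after the change, so $\|\mathsf T\|\le C_\gamma$. For any $a,b\in[0,1/\eta]$, the resolvent identity then gives
\[
\mathsf T=\frac1{1+|w|^2ab}\begin{pmatrix}|w|^2b&w\\-\bar w&|w|^2a\end{pmatrix}+O\big(C_\gamma\|G^k_{ee}-\diag(a,b)\|\big).
\]
Use this with $(a,b)=(a_i^k,b_j)$ for $\mathsf T_{ii}$, with $(a_i,b_j^k)$ for $\mathsf T_{\bar j\bar j}$, and with $(a_i,b_j)$ for the other two entries. It shows that the effect of the edge on $F$ is the effect of a potential $|w|^2b_j$ at row $i$, plus the effect of a potential $|w|^2a_i$ at column $j$, plus an error bounded by
\[
C_\gamma\Big(|G_{\bar ji}|+|(G\Sigma G)_{\bar ji}|+|(G\Sigma G)_{i\bar j}|+\sum_k\big(|G_{ki}|^3|G_{k\bar j}|+|G_{ki}||G_{k\bar j}|^3\big)\Big).
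\]
Here $\Sigma=\diag(\sigma_k(1+\beta_kG_{kk})^{-2})$. The matrices $G$ and $G\Sigma G$ have norm at most $C_\gamma$, so their rows and columns are bounded in $\ell^2$. The average of the error over $(i,j)$ is therefore at most $C_\gamma n^{-1/2}$.

As $s$ increases, each pair $(i,j)$ gains edges at rate $1/n$ and loses potentials of each kind at the same rate. For $0\le x\le1/\eta$ put
\[
q_i(x)=\frac1n\sum_j|w_{ij}|^2\Big(\frac{b_j}{1+|w_{ij}|^2xb_j}-v^t_{\bar j}(|w_{ij}|^2x)\Big),
\]
and define $q_{\bar j}$ symmetrically. The row terms contribute $-\sum_{k,i}\sigma_kG^k_{ki}G^k_{ik}\,q_i(a_i^k)$ to the derivative, and the column terms are analogous. Since $\sum_k|G_{ki}|^2\le C_\gamma$,
\[
\Big|\frac d{ds}\E'F\Big|\le C_\gamma\sqrt n+C_\gamma\sum_{l\le2n}\E'\sup_x|q_l(x)| .
\]

Adding an edge or a potential changes $G$ by a matrix of rank at most two and of bounded norm. So the changes in the diagonal entries have $\ell^1$ norm at most $C_\gamma$. By the Poisson variance bound, $q_l(x)$ and $q_l'(x)$ have variance at most $C_\gamma/n$. Also $|\E'q_l(x)|\le K^2\epsilon(s)$. Writing $q_l(x)=q_l(0)+\int_0^xq_l'$, we obtain
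\[
\E'\sup_x|q_l(x)|\le C_\gamma(n^{-1/2}+\epsilon(s)).
\]
Integrate from $s$ to $t$ and take the supremum over $\sigma_k$ and $\beta_k$. This gives $\epsilon(s)\le C_\gamma\int_s^t(n^{-1/2}+\epsilon(u))\,du$, and Gronwall's inequality completes the proof.
\end{proof}

The next proof rests on the observation that two large potentials in the same row raise the determinant by much less than the sum of their separate effects.

\begin{lemma}\label{lem:bounded}
For fixed $\gamma\ge1$, uniformly in $1/(2K)\le t\le2K$,
\[
\frac\gamma n\E\Tr L(M(t)-z)\le C\gamma^{-1/9}+o(1).
\]
\end{lemma}
\begin{proof}
We may assume that $\gamma$ is large. We bound $\Psi=\log\det\mathcal H$ in system $0$, where $N=B-z$, from above and from below. Put
\[
x_{ij}=|w_{ij}|^2\hat a_i\hat b_j,\qquad \Theta=\frac1n\sum_{i,j}\E'\log(1+x_{ij}).
\]
Note that $\E'\log(1+\beta G_{kk})=\int_0^\beta v_k^0(u)\,du$. Lemma \ref{lem:cavity} will therefore allow us to replace $a_i$ by $\hat a_i$ and $b_j$ by $\hat b_j$ in the sums below, at a total cost $O(C_\gamma\sqrt n)$.

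\smallskip
\noindent\emph{Upper bound.} By \eqref{expand}, $\Psi$ is a convex function of the logarithms of the potentials. If a potential $\beta$ sits at coordinate $k$, then $\partial\Psi/\partial\log\beta=\beta G_{kk}$. Let $\Psi_1$ be the value of $\Psi$ when every potential is replaced by $1$. Convexity gives
\[
\Psi\le\Psi_1+\sum_{\text{potentials}}\beta G_{kk}\log\beta .
\]
By \eqref{expand}, $\Psi_1$ is at most $\log\det(1+NN^*)$ plus the number of potentials. By Mecke's formula and Lemma \ref{lem:cavity}, the sum has mean
\[
\frac tn\sum_{i,j}\E'\frac{x_{ij}}{1+x_{ij}}\Big(\log(|w_{ij}|^2\hat b_j)+\log(|w_{ij}|^2\hat a_i)\Big)+O(C_\gamma\sqrt n).
\]
The two logarithms add up to $\log(|w_{ij}|^2x_{ij})$, and $\frac x{1+x}\log x\le\log(1+x)$. Hence
\begin{equation}\label{up}
\E'\Psi\le\log\det(1+NN^*)+t\Theta+Cn+C_\gamma\sqrt n .
\end{equation}

\smallskip
\noindent\emph{Lower bound.} Keep all column potentials, and let the row potentials arrive during a time interval $0\le u\le t$. Write $\Psi(u)$ and $a_i(u)$ for the values at time $u$. By \eqref{expand}, $\Psi(0)\ge\log|\det N|^2$ and $a_i(u)$ decreases in $u$. With $\beta_{ij}$ an independent copy of $|w_{ij}|^2\hat b_j$,
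\[
\frac d{du}\E'\Psi(u)=\frac1n\sum_{i,j}\E'\log(1+\beta_{ij}a_i(u)).
\]
Let $u\le t/2$. With probability at least $1-e^{-t/2}$, row $i$ receives a potential during $(u,t]$. The first one, $\beta'$, is distributed as $\beta_{ik}$ with $k$ uniform, and is independent of the system at time $u$. On this event $a_i(t)\le a_i(u)/(1+\beta'a_i(u))$. Consequently
\[
\log(1+\beta a_i(u))-\log(1+\beta a_i(t))\ge h(\beta,\beta',a_i(u)),
\]
where
\[
h(\beta,\beta',a)=\log\frac{(1+\beta a)(1+\beta'a)}{1+(\beta+\beta')a}=\log\Big(1+\frac{\beta\beta'a^2}{1+(\beta+\beta')a}\Big).
\]
The function $h$ increases in $a$, so we may replace $a_i(u)$ by an independent copy of $a_i(t)$. Integrating over $u$ and using Lemma \ref{lem:cavity}, we get
\begin{equation}\label{down}
\E'\Psi\ge\log|\det N|^2+t\Theta+\frac1{Cn^2}\sum_{i,j,k}\E'h(\beta_{ij},\beta_{ik}',\hat a_i)-C_\gamma\sqrt n ,
\end{equation}
where the three arguments of $h$ are independent.

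\smallskip
\noindent\emph{Comparison.} Visibility of row $i$ in $M(t)-z$ means $a_i\ge e^{0.4\gamma}$, and visibility of column $j$ means $b_j\ge e^{0.4\gamma}$. If all three arguments of $h$ come from visible coordinates, then $h\ge0.8\gamma-C\ge\gamma/2$. So the triple sum in \eqref{down} is at least $(\gamma/2)n^3(\E'\theta)^3$, where $\theta=\theta(M(t)-z)$.

The term $t\Theta$ cancels between \eqref{up} and \eqref{down}, leaving
\[
\gamma(\E'\theta)^3\le C+\frac Cn\sum_k\log\big(1+s_k(B-z)^{-2}\big)+C_\gamma n^{-1/2}.
\]
Average over $(B,W,z)$. Lemma \ref{lem:apriori} and Jensen's inequality give $\E\theta\le C\gamma^{-1/3}+o(1)$. Now apply Proposition \ref{prop:spread}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
The proof has three steps.

\smallskip
\noindent\textbf{Step 1: part (a) for Poisson noise.} Let $1/K\le t\le2K$. By Lemma \ref{lem:apriori} we may assume $\gamma=2\log(1/\eta)\ge2$. Take a large $\gamma'>\gamma$ and put $t'=t-3\gamma'^{-2/3}\ge1/(2K)$. Then $\E\cD_\eta(M(t))=\varphi(t,\gamma)-\varphi(t,\infty)$ equals
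\[
\big[\varphi(t,\gamma)-\varphi(t',\gamma)\big]+\big[\varphi(t',\gamma)-\varphi(t',\gamma')\big]+\big[\varphi(t',\gamma')-\varphi(t,\infty)\big].
\]
By \eqref{lip}, the first bracket is at most $3(\gamma+C)\gamma'^{-2/3}$. The second is the integral of $n^{-1}\E\Tr L$ over the levels in $[\gamma,\gamma']$. By Lemma \ref{lem:bounded} and bounded convergence, it is at most $C\gamma^{-1/9}+o(1)$. By Lemma \ref{lem:iterate}, the third is at most $C\gamma'^{-1/15}+o(1)$. Let $n\to\infty$ and then $\gamma'\to\infty$.

\smallskip
\noindent\textbf{Step 2: part (a) under Assumption A.} Let $\mathcal E$ be the set of pairs with $|w_{ij}|<1/K$. We may assume that $|\mathcal E|\le Kn$ always. Indeed, this changes $M_n$ only on an event of probability $o(1)$, and by Lemma \ref{lem:apriori} it changes $\E\cD_\eta$ by $o(1)$.

Absorb the terms $w_{ij}\chi_{ij}$ with $(i,j)\in\mathcal E$ into $B$, and reset these weights to $1$. Consider the resulting Poisson model at time $t=np_n/(1-p_n)$. Given $(B,W,\mathcal E)$, the event that all $\xi_{ij}\le1$ and that $\xi_{ij}=0$ on $\mathcal E$ has probability at least $e^{-t^2/2-tK}$. Conditionally on this event, $M(t)$ has the conditional law of $M_n$. Hence
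\begin{equation}\label{depoisson}
\E F(M_n)\le C\,\E F(M(t))\quad\text{for every measurable }F\ge0,
\end{equation}
and (a) follows from Step 1.

\smallskip
\noindent\textbf{Step 3: part (b).} Put $U_\gamma(z)=\int\log(s^2+e^{-\gamma})\,d\nu_z(s)$. The bound on $\E\cS(M_n)$ and Lemma \ref{lem:apriori} provide uniform integrability. Thus, for fixed $\gamma$, $n^{-1}\Phi_\gamma(M_n-z)\to U_\gamma(z)$ in $L^1(\Pp\otimes\omega)$.

The functions $U_\gamma$ are bounded in $L^1(\omega)$ and decrease to $2U$, so they converge to $2U$ in $L^1(\omega)$. By (a),
\[
n^{-1}\log|\det(M_n-z)|\to U(z)\quad\text{in }L^1(\Pp\otimes\omega).
\]
Formula \eqref{girko} gives $\int f\,d\mu_{M_n}\to\int f\,d\mu$ in probability for $f\in C_c^\infty(\C)$. Finally, Weyl's inequality $\sum_k\log^+|\lambda_k|\le\sum_k\log^+s_k$ shows that $\E\mu_{M_n}$ is tight. So $\mu$ is a probability measure and the convergence is weak.
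\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:small}}]
Let $c\le1$, $t=c/(1-c/n)$ and $F_n=n^{-1}\Phi_\infty(M(t)-z)$. As in Step 3 above, $n^{-1}\Phi_\gamma(B_n-z)\to U_\gamma$ and $U_\gamma\downarrow2U$ in $L^1(\omega)$. Since $\Phi_\infty\le\Phi_\gamma$, \eqref{lip} gives, for each $\gamma$,
\[
\limsup_n\E(F_n-2U)^+\le\E|U_\gamma-2U|+(\gamma+C)c .
\]
Lemma \ref{lem:iterate}, with $t'=0$ and level $(3/c)^{3/2}$, gives
\[
\liminf_n\E(F_n-2U)\ge-Cc^{1/10}.
\]
The constants do not depend on $c$. Therefore $\limsup_n\E|F_n-2U|\to0$ as $c\downarrow0$. By \eqref{depoisson} the same is true for $M_n^c$. We conclude by \eqref{girko} and tightness, and obtain $c_n$ by a diagonal argument.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:univ}}]
In this proof constants may also depend on $\alpha$ and $\sup_n\cS(A_n)$.

\smallskip
\noindent\textbf{Step 1: $A_n+X_n$ satisfies Assumption A.} Put $p=1/(2Kn)$. For $i\ne j$, let $P$ be the law of $x_{ij}$. Let $P_0$ be its conditional law on $\{|x|\le1/(2K)\}$, an event of probability $\pi_0\ge1-C/n$. Let $P_1$ be its conditional law on $\{1/K\le|x|\le K\}$. By Assumption B(ii),
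\[
P'=P+\frac{p\pi_0}{1-p}(P_0-P_1)
\]
is a probability measure. Draw $y\sim P'$ and $y_1\sim P_1$ independently. Set $w_{ij}=y_1-y$ if $|y|\le1/(2K)$, and $w_{ij}=0$ otherwise. Then $y+w_{ij}\chi_{ij}$ has law $P$ when $\chi_{ij}$ is Bernoulli$(p)$. On the diagonal take $w_{ii}=0$.

The non-zero weights have modulus between $1/(2K)$ and $2K$. With probability tending to $1$, at most $Cn$ weights vanish. For condition (iii), split $X_n$ into its entries of modulus at most $1$ and the rest. Apply the inequality $\sum_ks_k(Y)^q\le\sum_{i,j}|y_{ij}|^q$, valid for $0<q\le2$, with $q=2$ to the first part and $q=\alpha$ to the second. This gives $\E\cS(X_n)\le C$, and (iii) follows.

\smallskip
\noindent\textbf{Step 2: comparison at a fixed level.} By Theorem \ref{thm:main}(a), \eqref{girko} and tightness, it suffices to show that for fixed $\gamma$,
\[
n^{-1}\E\big|\Phi_\gamma(A_n+X_n-z)-\Phi_\gamma(A_n+X_n'-z)\big|\to0 ,
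\]
with $X_n$ and $X_n'$ independent. Setting to zero the entries of modulus above $T\ge1$ affects at most $KnT^{-\alpha}$ rows on average. By \eqref{delete}, we may therefore assume that all entries are bounded by $T$. Their means and second moments are then $O(1/n)$.

Let $N$ be any matrix, and let $G$, $a_i$, $b_j$ correspond to $\mathsf U=\mathsf V=\eta$. Adding $x$ to the entry $(i,j)$, with $|x|\le T$, changes $\Phi_\gamma(N)$ by
\[
\log\big(|1+xG_{\bar ji}|^2+|x|^2a_ib_j\big)=\log(1+|x|^2a_ib_j)+2\operatorname{Re}(xG_{\bar ji})+O(|x|^2|G_{\bar ji}|).
\]
The implied constant depends only on $T$ and $\gamma$. In particular the change is $O(|x|)$. By the Efron--Stein inequality, both values of $\Phi_\gamma$ have variance $O(n)$ given $z$.

To compare the means, take each entry independently from $X_n$ with probability $s$ and from $X_n'$ otherwise. The first term in the expansion has the same mean for $x_{ij}$ and $x_{ij}'$. So the derivative of the mean in $s$ is $O(n^{-1}\sum_{i,j}\E|G^{ij}_{\bar ji}|)$, where $G^{ij}$ is the inverse with the noise at $(i,j)$ set to zero. This differs from the inverse $G$ of the full interpolated matrix by $O(|x_{ij}|+|x_{ij}'|)$ in norm. Since $\sum_{i,j}|G_{\bar ji}|=O(n^{3/2})$ and $\E|x_{ij}|=O(n^{-1/2})$, the derivative is $O(\sqrt n)$.
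\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{cor:kernel}}]
By Step 1 of the previous proof and Theorem \ref{thm:main}(b), we need only show that $\nu_{X_n-z}$ converges for each fixed $z$.

Let $Y_n$ be obtained by truncating the entries at $T$ and centering them. The centering matrix has bounded Hilbert--Schmidt norm, so it does not affect limiting singular value distributions. It also leaves the kernels $g^T_{2k}$ unchanged.

For $\epsilon_1,\dots,\epsilon_m\in\{1,*\}$, expand $n^{-1}\E\Tr(Y_n^{\epsilon_1}\cdots Y_n^{\epsilon_m})$ over closed walks. A walk contributes only if it uses each of its entries at least twice. The walks of a given shape, with $v$ vertices and $e$ distinct entries, contribute $O(n^{v-1-e})$. As $v\le e+1$, only walks on trees survive, and each edge of the tree must correspond to a single entry. That entry is crossed alternately as $y_{ij}$ and as $\bar y_{ij}$. Thus the limit is
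\begin{equation}\label{starmoments}
\sum_\sigma\int_{[0,1]^{|\sigma|+1}}\prod_{V\in\sigma}g^T_{|V|}(u_{V^-},u_{V^+})\,du .
\end{equation}
Here $\sigma$ runs over those partitions in $SS(m)$ in which successive elements of each block carry different symbols $\epsilon$. There is one variable for each vertex of the tree. The edge $V$ is crossed from $V^-$ to $V^+$ at the steps with symbol $1$.

The sum \eqref{starmoments} is at most $(C_Tm)^m$, so Carleman's condition holds for the symmetrized singular value distribution of $Y_n-z$. Hence $\E\nu_{Y_n-z}$ converges to a law $\nu_z^T$. Changing one row moves the distribution function of $\nu_{Y_n-z}$ by at most $1/n$. So by Azuma's inequality, $\nu_{Y_n-z}\to\nu_z^T$ in probability.

The truncation affects at most $KnT^{-\alpha}$ rows on average. Hence $\nu_z^T$ converges as $T\to\infty$ to a law $\nu_z$, and $\nu_{X_n-z}\to\nu_z$ in probability. Finally, \eqref{starmoments} vanishes unless the two symbols occur equally often. So $\nu_z$ depends only on $|z|$, and the LSD is rotation invariant.
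\end{proof}

\section{Discussion}\label{sec:disc}
We now apply the main results to the models of Section \ref{sec:intro}, and then examine the assumptions.

\subsection{Result \ref{res:SSS} and a non-homogeneous extension}
\begin{result}
Let $g$ be a bounded Riemann integrable function on $[0,1]^2$ with $\inf g>0$. Include each arc $i\to j$ independently with probability $g(i/n,j/n)/n$. Then the LSD of the adjacency matrix exists and is rotation invariant. It does not change if the arcs carry arbitrary weights of modulus one, either deterministic or independent.
\end{result}
\begin{proof}
Assumption B holds, and $g_{2k}^T=g$ for all $k$ and $T\ge1$. Apply Corollary \ref{cor:kernel}.
\end{proof}
Constant $g$ gives Result \ref{res:SSS}. Step functions give directed stochastic block models, and products $g(x,y)=g_1(x)g_2(y)$ give directed Chung--Lu graphs. Loops may be included or excluded.

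\subsection{Result \ref{res:BCC}: heavy tails with a profile}
\begin{result}
Let $\xi_{ij}$ be i.i.d.\ symmetric complex variables with $\Pp(|\xi_{11}|>u)\sim u^{-a}$, where $0<a<2$. Let $\sigma$ be continuous and positive on $[0,1]^2$. Then the LSD of the matrix $\big(n^{-1/a}\sigma(i/n,j/n)\xi_{ij}\big)$ exists.
\end{result}
\begin{proof}
Assumption B holds with any $\alpha<a$. Corollary \ref{cor:kernel} applies with $g^T_{2k}=\sigma^a\,aT^{2k-a}/(2k-a)$.
\end{proof}
No density is needed here. One may also add an independent Gaussian matrix with a continuous variance profile of order $1/n$.

\subsection{Results \ref{res:TV} and \ref{res:Sniady}: perturbing a given matrix}
Corollary \ref{cor:univ} extends Result \ref{res:TV} to bounded mean degree. The laws of the moduli $|x_{ij}|$ take over the role of the variance. Theorem \ref{thm:small} shows that the $n^2$ Gaussian entries in Result \ref{res:Sniady} can be replaced by $o(n)$ entries equal to $1$. For a fixed amount of noise we have the following.

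\begin{result}
Let $\mathcal G_n$ be digraphs on $[n]$ with uniformly bounded in- and out-degrees, converging in the Benjamini--Schramm sense. For each ordered pair, independently add an arc with probability $c/n$, where $c>0$. Then the LSD of the adjacency matrix exists and depends only on $c$ and the local limit of $\mathcal G_n$.
\end{result}
\begin{proof}
The perturbed digraphs converge locally in probability. In the limit each vertex receives Poisson$(c)$ new incoming arcs and Poisson$(c)$ new outgoing arcs. Each new arc is attached to an independent copy of the local limit of $\mathcal G_n$, and the construction is repeated.

Removing the arcs at vertices of very large degree changes the adjacency matrix in a small fraction of its rows. After this removal, the moments of the squared singular values are averages of bounded local functions. Hence $\nu_{M_n-z}$ converges for every $z$, and Theorem \ref{thm:main}(b) applies.
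\end{proof}
For example, a directed path and a directed cycle have different LSDs, but the same LSD after this perturbation, for every $c>0$.

\subsection{Sharpness and remaining cases}
The lower bound on $np_n$ in Assumption A cannot be dropped. Suppose $np_n\to0$, and choose $\ell_n\to\infty$ with $\ell_n=o(n)$ and $\ell_nnp_n\to0$. Let $B_n$ be a direct sum of nilpotent Jordan blocks of size $\ell_n$, with one smaller block if necessary, and let all $w_{ij}=1$.

Then $M_n$ differs from a cyclic shift by a matrix of rank $o(n)$. So the measure \eqref{brown} is the uniform law on the unit circle. On the other hand, any directed cycle in $M_n$ gives a cycle of added arcs between the blocks. The expected number of the latter is at most $\sum_{k\ge1}(2\ell_nnp_n)^k\to0$. Thus $M_n$ is nilpotent with probability tending to $1$, and its LSD is $\delta_0$.

Our results do not cover kernels that vanish on a set of positive measure, such as sparse band matrices. Nor do they cover the case $g_4=0$, in which all entries are small and the results quoted after Result \ref{res:TV} are the relevant ones. We have proved convergence in probability only, and we do not expect the exponent $1/9$ in Theorem \ref{thm:main} to be optimal.

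\begin{thebibliography}{99}\small
\bibitem{AB} M. Aizenman and D. J. Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.} 108 (1987).
\bibitem{BCC} C. Bordenave, P. Caputo and D. Chafa\"\i. Spectrum of non-Hermitian heavy tailed random matrices. \emph{Comm. Math. Phys.} 307 (2011).
\bibitem{BC} C. Bordenave and D. Chafa\"\i. Around the circular law. \emph{Probab. Surv.} 9 (2012).
\bibitem{BSSS} A. Bose, K. Saha, A. Sen and P. Sen. Random matrices with independent entries: beyond non-crossing partitions. arXiv:2103.09443.
\bibitem{CEGHR} A. Coja-Oghlan, A. Erg\"ur, P. Gao, S. Hetterich and M. Rolvien. The rank of sparse random matrices. \emph{Random Structures Algorithms} 62 (2023).
\bibitem{CHNR} N. Cook, W. Hachem, J. Najim and D. Renfrew. Non-Hermitian random matrices with a variance profile (I): deterministic equivalents and limiting ESDs. \emph{Electron. J. Probab.} 23 (2018).
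\bibitem{FL} S. Franz and M. Leone. Replica bounds for optimization problems and diluted spin systems. \emph{J. Stat. Phys.} 111 (2003).
\bibitem{GWZ} A. Guionnet, P. M. Wood and O. Zeitouni. Convergence of the spectral measure of non-normal matrices. \emph{Proc. Amer. Math. Soc.} 142 (2014).
\bibitem{HS} Y. Han and Z. Song. A new second-moment method for spectral measures of inhomogeneous non-Hermitian random matrices. arXiv:2611.25547.
\bibitem{HH} Y. He and J. Huang. The oriented Kesten--McKay law for random regular digraphs. arXiv:2609.05297.
\bibitem{Kl} D. J. Kleitman. On a lemma of Littlewood and Offord on the distributions of linear combinations of vectors. \emph{Adv. Math.} 5 (1970).
\bibitem{KP} A. Knowles and S. Polzer. Density of states of randomly sprinkled graphs. arXiv:2609.17348.
\bibitem{LP} G. Last and M. Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2017.
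\bibitem{Mon} A. Montanari. Estimating random variables from random sparse observations. \emph{Eur. Trans. Telecommun.} 19 (2008).
\bibitem{RT} M. Rudelson and K. Tikhomirov. The sparse circular law under minimal assumptions. \emph{Geom. Funct. Anal.} 29 (2019).
\bibitem{SSS} A. Sah, J. Sahasrabudhe and M. Sawhney. The limiting spectral law for sparse iid matrices. arXiv:2310.17635.
\bibitem{Sniady} P. \'Sniady. Random regularization of Brown spectral measure. \emph{J. Funct. Anal.} 193 (2002).
\bibitem{TV} T. Tao and V. Vu, with an appendix by M. Krishnapur. Random matrices: universality of ESDs and the circular law. \emph{Ann. Probab.} 38 (2010).
\bibitem{Wood} P. M. Wood. Universality and the circular law for sparse random matrices. \emph{Ann. Appl. Probab.} 22 (2012).
\end{thebibliography}
\end{document}
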